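\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\OO{\mathcal{O}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cC{\mathcal{C}}
\newcommand\dto{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Nef}{Nef}
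\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\newcommand\Nefe{\Nef^e}
\newcommand\Pseff{\overline{\Eff}}

\begin{document}

\title[Finiteness of Calabi--Yau fibrations]{Lifting automorphisms along Calabi--Yau fibrations and an application to the Cone Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a strict Calabi--Yau manifold of arbitrary dimension has only finitely many fibrations over curves and surfaces, up to automorphisms. If it fibers in relative dimension at most five over a tower of curves and surfaces, then it has only finitely many fibrations of any kind, up to automorphisms. Both statements are predicted by the Kawamata--Morrison Cone Conjecture. We deduce them from a theorem which lifts automorphisms from the base of a fibration, with no assumption on the fibers. We also prove the Cone Conjecture, for nef and movable cones, for all strict Calabi--Yau fiber products over curves whose N\'eron--Severi space decomposes. The proofs use recent preprints on good minimal models, on rationally connected Calabi--Yau pairs, and on boundedness.
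\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cone Conjecture}

A \emph{contraction} of a normal projective variety $X$ is a surjective morphism $f:X\to Y$ with connected fibers onto a normal projective variety. It is a \emph{fibration} if $\dim Y<\dim X$. Each contraction determines a face of the nef cone $\Nef(X)$. A Fano manifold has finitely many contractions. A manifold with trivial canonical bundle can have infinitely many, as many K3 surfaces and Schoen's threefolds do. Morrison, Kawamata and Totaro \cite{Mo93,Ka97,To10} conjectured that the automorphism group is always responsible for this.

\begin{conjecture}[Cone Conjecture]\label{conj}
Let $(X,\Delta)$ be a $\QQ$-factorial klt Calabi--Yau pair.
\begin{enumerate}
\item The contractions of $X$ form finitely many orbits under $\Aut(X,\Delta)$.
\item The action of $\Aut(X,\Delta)$ on $\Nefe(X):=\Nef(X)\cap\Eff(X)$ has a rational polyhedral fundamental domain.
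\end{enumerate}
\end{conjecture}

The \emph{movable} and the \emph{effective} Cone Conjectures are the analogues of (2) for the action of pseudo-automorphisms on the movable effective cone and on the effective cone.

F.~Xu \cite{Xu26} recently settled these conjectures for rationally connected pairs. The central remaining case is that of \emph{irreducible Calabi--Yau varieties} (Definition~\ref{def-icy}). This class contains the strict Calabi--Yau manifolds of dimension at least three and all their minimal models. In this paper we study the part of Conjecture~\ref{conj} which concerns the fibrations of these varieties.

\subsection{Lifting automorphisms}

Gachet, Lin and Wang \cite{GLW} proved the Cone Conjecture for the nef cones of Schoen varieties $X=W_1\times_{\PP^1}W_2$. The automorphisms they need come from the bases of the two fibrations $X\to W_i$, and they lift because $X$ is a fiber product. This suggests a general question.

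\begin{question}
Let $g:X\to Z$ be a fibration of a Calabi--Yau variety. Which automorphisms of $Z$ lift to $X$?
\end{question}

It turns out that enough of them always do.

\begin{theorem}\label{thm-lift}
Let $X$ be a $\QQ$-factorial terminal projective variety with $K_X\sim0$, and let $g:X\to Z$ be a fibration. There is a klt Calabi--Yau pair $(Z,B)$ such that the elements of $\Aut(Z,B)$ which lift to automorphisms of $X$ form a subgroup of finite index.
\end{theorem}

Nothing is assumed about the fibers of $g$. In particular, we do not need the Cone Conjecture for them. Together with Xu's theorem, this gives Conjecture~\ref{conj} on every face of the nef cone defined by a fibration.

\begin{corollary}\label{cor-face}
Let $g:X\to Z$ be a fibration of an irreducible Calabi--Yau variety, and let $\Aut(X;g)$ be its stabilizer in $\Aut(X)$. The action of $\Aut(X;g)$ on $g^*\Nefe(Z)$ has a rational polyhedral fundamental domain. The fibrations of $X$ which factor through $g$ form finitely many $\Aut(X;g)$-orbits.
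\end{corollary}

\subsection{Finiteness of fibrations}

We call a contraction $X\to Y$ \emph{accessible} if there is a sequence of contractions
\[
Y=Y_r\to Y_{r-1}\to\dots\to Y_0=\mathrm{pt},\qquad \dim Y_k\le\dim Y_{k-1}+2 .
\]
The length $r$ is arbitrary. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be an irreducible Calabi--Yau variety of any dimension.
\begin{enumerate}
\item The fibrations of $X$ over curves and surfaces form finitely many $\Aut(X)$-orbits. More generally, so do all the accessible fibrations of $X$.
\item If $X$ has one accessible contraction of relative dimension at most five, then all the fibrations of $X$ form finitely many $\Aut(X)$-orbits.
\end{enumerate}
\end{theorem}

The hypothesis of (2) holds whenever $X$ has a morphism to a product of curves and surfaces whose image has dimension at least $\dim X-5$. For instance, it holds for sixfolds fibered over a curve, for sevenfolds fibered over a surface, and automatically in dimension at most five. In terms of cones, we obtain the following statement.

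\begin{corollary}\label{cor-cone}
Let $X$ be an irreducible Calabi--Yau variety. There is a rational polyhedral cone $\Pi\subset\Nefe(X)$ such that $\Aut(X)\cdot\Pi$ contains every class in $\Nefe(X)$ of numerical dimension at most two. Under the hypothesis of Theorem~\ref{main}(2), one can choose $\Pi$ so that $\Aut(X)\cdot\Pi$ contains every class in $\Nefe(X)$ which is not big.
\end{corollary}

For fiber products over a curve, the two projections control the big classes as well. Here the factors are arbitrary, and need not come from the construction in \cite{GLW}.

\begin{theorem}\label{thm-fp}
Let $\phi_i:W_i\to C$, $i=1,2$, be fibrations over a curve. Assume that $X=W_1\times_CW_2$ is a strict Calabi--Yau manifold, and that the projections $p_i:X\to W_i$ satisfy
\[
N^1(X)_\RR=p_1^*N^1(W_1)_\RR+p_2^*N^1(W_2)_\RR .
\]
Then the effective and movable Cone Conjectures hold for $X$. Moreover, $X$ has finitely many minimal models up to isomorphism, and each of them satisfies Conjecture~\ref{conj}.
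\end{theorem}

These results fall short of the full Cone Conjecture. Outside Theorem~\ref{thm-fp}, we prove nothing about big classes or birational contractions. For fibrations, the first case left open is that of sixfolds fibered over threefolds.

\subsection{Relation to other work}

\subsubsection{Finiteness of fibrations}
Conjecture~\ref{conj} is known for surfaces \cite{St85,Ka97,To10}. Oguiso and Sakurai \cite{OS01} treated the contractions of Calabi--Yau threefolds defined by classes orthogonal to $c_2$. The link between finiteness and boundedness of elliptic Calabi--Yau varieties is developed in \cite{FHS,FX26}, in dimensions three and four. The boundedness theorems of Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} hold in every dimension, but they require abelian or symplectic fibers. The fibers in Theorem~\ref{main}(1) have dimension $\dim X-1$ or $\dim X-2$ when the base is a curve or a surface, and we use no boundedness statement for such fibers.

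\subsubsection{Lifting automorphisms}
Xu \cite[Lemma~2.7]{Xu26} lifts automorphisms along Mori fiber spaces and divisorial contractions, as a consequence of a finiteness hypothesis. We go in the opposite direction, from lifting to finiteness. Our proof rests on Ambro's work on the moduli divisor \cite{Amb05}. It also borrows two classical ideas: the separatedness argument of Matsusaka and Mumford \cite{MM64}, and the finiteness of twists with prescribed ramification, familiar from the Shafarevich conjecture.

\subsubsection{Fiber products}
The movable Cone Conjecture for Schoen's threefolds is due to Gachet, Lin, Stenger and Wang \cite{GLSW}. The decomposition of the pseudoeffective cone used for Theorem~\ref{thm-fp} follows the proof of the nef cone decomposition in \cite{GLW}, with movable curves in place of arbitrary ones.

\subsubsection{Recent results used in the proofs}
We rely on several recent preprints. They provide the existence of good minimal models (due to OpenAI; we refer to the proof in \cite{HJL26}), Xu's theorem, the boundedness theorems of \cite{EFGMS}, Serebrennikov's constructibility theorem \cite{Se26}, and the relative finiteness theorem of Moraga and Stark \cite{MS24}. Each is stated in Section~\ref{sec-prel} in the form that we use.

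\subsection{Structure of the paper}
Section~\ref{sec-prel} collects definitions and known results. Theorem~\ref{thm-lift} and Corollary~\ref{cor-face} are proven in Section~\ref{sec-lift}. Section~\ref{sec-small} deals with fibrations of relative dimension at most two. In Section~\ref{sec-appl}, we prove Theorem~\ref{main}, Corollary~\ref{cor-cone} and Theorem~\ref{thm-fp}.

\section{Preliminaries}\label{sec-prel}

The ground field is $\CC$, and our terminology for singularities is that of \cite{KM98}.

\subsection{Notations}

We identify two contractions of $X$ if they differ by an isomorphism of their targets. Thus two contractions of $X$ are in the same $\Aut(X)$-orbit exactly when they are isomorphic as morphisms. A divisor is \emph{vertical} for a contraction if none of its components dominates the target.

A \emph{birational contraction} is a birational map of normal projective varieties whose inverse contracts no divisor. A \emph{small $\QQ$-factorial modification} (SQM) of $X$ is a birational map to a normal projective $\QQ$-factorial variety which is an isomorphism in codimension one. These maps are also taken up to isomorphisms of the target. We write $\PsAut(X)$ for the group of birational self-maps which are isomorphisms in codimension one. The subgroups $\Aut(X,\Delta)$ and $\PsAut(X,\Delta)$ consist of the maps preserving $\Supp\Delta$. If $X$ is terminal and $K_X$ is nef, then $\PsAut(X)=\Bir(X)$.

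For a nonzero rational function $u$, we write $(u)_0$ and $(u)_\infty$ for its divisors of zeros and poles.

\begin{lemma}\label{lem-three}
Let $u$ be a nonconstant rational function on a normal projective variety $Z$. If $\gamma\in\PsAut(Z)$ preserves each component of $(u)_0$, $(u-1)_0$ and $(u)_\infty$, then $\gamma^*u=u$.
\end{lemma}

\begin{proof}
There are constants $c,c'$ with $\gamma^*u=cu$ and $\gamma^*(u-1)=c'(u-1)$. Hence $cu-1=c'u-c'$, so $c=c'=1$.
\end{proof}

\subsection{Calabi--Yau varieties and pairs}

A \emph{klt Calabi--Yau pair} is a projective klt pair $(Z,B)$ with $B$ an effective $\QQ$-divisor and $K_Z+B\equiv0$. We do not assume that $Z$ is $\QQ$-factorial. A \emph{strict Calabi--Yau manifold} is a simply connected projective manifold $X$ with $K_X\sim0$ and $H^p(X,\OO_X)=0$ for $0<p<\dim X$.

\begin{definition}\label{def-icy}
An \emph{irreducible Calabi--Yau variety} is a $\QQ$-factorial terminal projective variety $X$ of dimension $n\ge3$ with $K_X\sim0$, such that no finite quasi-\'etale cover of $X$ carries a nonzero reflexive $p$-form with $0<p<n$.
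\end{definition}

This class is stable under SQMs. The next lemma is well known; compare \cite{KL09}.

\begin{lemma}\label{lem-rc}
The base of a fibration of an irreducible Calabi--Yau variety $X$ is rationally connected.
\end{lemma}

\begin{proof}
Otherwise, the maximal rationally connected quotient of the base gives a dominant map $\psi:X\dto T$, with $T$ smooth projective and $0<\dim T<\dim X$. The divisor $K_T$ is pseudoeffective by \cite{GHS03,BDPP}. Hence $\psi^*\Omega_T^1$ defines a subsheaf of $\Omega_X^{[1]}$ of rank $\dim T$ and of nonnegative degree. This contradicts the stability of $T_X$ \cite[Proposition~8.20]{GKP16}.
\end{proof}

An isomorphism of polarized varieties $(F,\xi)\to(F',\xi')$ will mean an isomorphism under which the line bundle $\xi'$ pulls back to a line bundle isomorphic to $\xi$.

\begin{lemma}\label{lem-pol}
Let $F$ be a projective variety with canonical singularities and $K_F\sim0$, and let $\xi$ be an ample line bundle on $F$. Then $\Aut(F,\xi)$ is finite. If $\xi'$ is algebraically equivalent to $\xi$, then $(F,\xi')\simeq(F,\xi)$.
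\end{lemma}

\begin{proof}
The group $\Aut(F,\xi)$ is linear algebraic, and $F$ is not uniruled, so this group is finite. Let $d=\dim F$. By Hodge symmetry \cite[Proposition~6.9]{GKP16} and Serre duality,
\[
\dim\Aut^0(F)=h^0(F,\Omega_F^{[d-1]})=h^{d-1}(F,\OO_F)=h^1(F,\OO_F).
\]
So $\Aut^0(F)$ acts with finite stabilizers on the connected component of $\xi$ in the Picard scheme, which is irreducible of the same dimension. Every orbit is open, and hence there is only one.
\end{proof}

\subsection{Minimal models}

\begin{theorem}[OpenAI; see {\cite[Theorem~1.1]{HJL26}}]\label{thm-gmm}
Let $(X,\Delta)$ be a log canonical pair with real coefficients, projective over a quasi-projective variety $S$. If $K_X+\Delta$ is pseudoeffective over $S$, then $(X,\Delta)$ has a good minimal model over $S$.
\end{theorem}

We use three standard consequences for a $\QQ$-factorial klt Calabi--Yau pair $(X,\Delta)$.
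\begin{enumerate}
\item[(M1)] Every class in $\Nefe(X)$ is the pullback of an ample real class by a contraction.
\item[(M2)] A divisor whose linear system is nonempty and has no fixed component becomes semiample on an SQM of $X$.
\item[(M3)] Let $X\to Z$ be a contraction, and let $\Pi\subset N^1(X/Z)_\RR$ be a cone spanned by finitely many effective divisors. Only finitely many SQMs of $X$ over $Z$ have a relative ample cone which meets $\Pi$.
\end{enumerate}
The first two follow by applying Theorem~\ref{thm-gmm} to $(X,\Delta+\varepsilon D)$ with $D$ effective. The third is the finiteness of models on a rational polytope; see \cite{SC11} and \cite[Section~2]{LZ22}.

\subsection{The results of Looijenga and Xu}

Let $C$ be an open convex cone, whose closure contains no line, in a real vector space with a lattice. Let $C^+$ be the convex hull of the rational points of $\overline C$. Let $\Gamma$ be a group of automorphisms of the lattice which preserves $C$. The action is \emph{of polyhedral type} if $C\subset\Gamma\cdot\Pi$ for some rational polyhedral cone $\Pi\subset C^+$. This property passes to subgroups of finite index, and to larger groups preserving $C$ and the lattice.

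\begin{proposition}[{\cite{Lo14}; see \cite[Section~3]{GLSW}}]\label{pro-looij}
If the action is of polyhedral type, then $\Gamma\cdot\Pi=C^+$, and $\Gamma$ has a rational polyhedral fundamental domain on $C^+$. The action on any face of $C^+$ of its stabilizer is again of polyhedral type.
\end{proposition}

The next two results are proven in their sources under the assumption that good minimal models exist, which Theorem~\ref{thm-gmm} provides.

\begin{theorem}[{\cite[Theorem~1.3]{Xu26}}]\label{thm-xu}
Let $(Z,B)$ be a rationally connected $\QQ$-factorial klt Calabi--Yau pair. Then Conjecture~\ref{conj} and the movable Cone Conjecture hold for $(Z,B)$, and the SQMs of $Z$ form finitely many $\PsAut(Z,B)$-orbits.
\end{theorem}

\begin{theorem}[{\cite{GLSW}}]\label{thm-glsw}
For a $\QQ$-factorial klt Calabi--Yau pair, the movable and the effective Cone Conjectures are equivalent. They imply that the targets of its SQMs form finitely many isomorphism classes of pairs, and that each target satisfies Conjecture~\ref{conj}(2).
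\end{theorem}

The base of a fibration need not be $\QQ$-factorial, so we record a variant of Theorem~\ref{thm-xu}.

\begin{lemma}\label{lem-base}
Let $(Z,B)$ be a rationally connected klt Calabi--Yau pair.
\begin{enumerate}
\item The action of $\Aut(Z,B)$ on the ample cone $C$ of $Z$ is of polyhedral type, and $C^+=\Nefe(Z)$. The contractions of $Z$ form finitely many $\Aut(Z,B)$-orbits.
\item The birational contractions $Z\dto Z'$ form finitely many $\PsAut(Z,B)$-orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q:(\widetilde Z,\widetilde B)\to(Z,B)$ be a small $\QQ$-factorialization \cite{BCHM}. By Theorem~\ref{thm-xu} and Proposition~\ref{pro-looij}, the cone $\Nefe(\widetilde Z)$ is the convex hull of the rational nef classes. By (M1), its face orthogonal to the curves contracted by $q$ is $q^*\Nefe(Z)$. In particular $C^+=\Nefe(Z)$. The stabilizer of this face in $\Aut(\widetilde Z,\widetilde B)$ descends to $Z$, so Proposition~\ref{pro-looij} gives a rational polyhedral cone $\Pi$ with $\Aut(Z,B)\cdot\Pi=\Nefe(Z)$. Up to $\Aut(Z,B)$, each contraction of $Z$ is defined by a class in $\Pi$. Two classes in the relative interior of the same face of $\Pi$ vanish on the same curves, and so define the same contraction. This proves (1).

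For (2), apply (M2) to the strict transform on $\widetilde Z$ of a very ample linear system on $Z'$. It shows that $\widetilde Z\dto Z'$ is an SQM followed by a contraction. By Theorem~\ref{thm-xu}, there are finitely many SQMs up to $\PsAut(\widetilde Z,\widetilde B)=\PsAut(Z,B)$. By the same theorem, each target has finitely many contractions up to its automorphisms preserving the boundary.
\end{proof}

\subsection{Boundedness and constructibility}

\begin{theorem}[{\cite{EFGMS}}]\label{thm-efgms}
Fix $n$. The fibrations of $n$-dimensional irreducible Calabi--Yau varieties whose general fiber is an abelian variety or a K3 surface are birationally bounded. That is, there are projective morphisms $\cX\to\cY\to T$ of schemes of finite type such that each of these fibrations is birationally equivalent to $\cX_t\to\cY_t$ for some closed point $t\in T$.
\end{theorem}

\begin{theorem}[{\cite{Se26}; see \cite[Theorem~2.8]{Xu26}}]\label{thm-ser}
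Let $\cX\to T$ be a projective surjective morphism of normal varieties with connected fibers, and let $X$ be a $\QQ$-factorial klt projective variety with $K_X\equiv0$. There is a morphism of finite type $T'\to T$ with the following properties. Its image contains every $t$ such that $\cX_t$ is isomorphic to $X$ in codimension one. Over each connected component of $T'$, the pullback of $\cX$ is a product, with fiber isomorphic to $X$ in codimension one.
\end{theorem}

\begin{theorem}[{\cite{MS24}}]\label{thm-ms}
Let $X\to Y$ be a fibration of relative dimension at most two, with $X$ klt and $\QQ$-factorial and $K_X\equiv0$. The SQMs of $X$ over $Y$ form finitely many orbits under the pseudo-automorphisms of $X$ over $Y$.
\end{theorem}

\section{Lifting automorphisms from the base}\label{sec-lift}

In this section, $X$ is a $\QQ$-factorial terminal projective variety with $K_X\sim0$, and $g:X\to Z$ is a fibration. We may assume that $\dim Z>0$. We fix a very ample line bundle $\xi$ on $X$. We set $K=\CC(Z)$ and write $(X_K,\xi_K)$ for the polarized generic fiber.

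We first construct birational lifts. This step uses none of the recent results quoted above.

\begin{proposition}\label{pro-birlift}
There are a klt Calabi--Yau pair $(Z,B)$ and a subgroup $\Gamma\subset\PsAut(Z,B)$ of finite index with the following property. For each $\gamma\in\Gamma$, there is $h\in\Bir(X)$ such that $g\circ h=\gamma\circ g$, and $h^*\xi-\xi$ is linearly equivalent to a vertical divisor.
\end{proposition}

We will choose $B$ so that its symmetries fix the moduli of the fibers, up to finite index. Pulling back by such a symmetry then only twists the generic fiber, and we will see that finitely many twists occur.

\subsection{The choice of the boundary}

The canonical bundle formula reads
\[
K_Z+\Delta_Z+M_Z\sim_\QQ0 .
\]
Here $\Delta_Z=\sum_P(1-t_P)P$, where $t_P\le1$ is the log canonical threshold of $g^*P$ over the generic point of the prime divisor $P$. We use two theorems of Ambro.
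\begin{enumerate}
\item[(A1)] There is a klt pair $(Z,B_0)$ with $K_Z+B_0\sim_\QQ0$ \cite[Theorem~0.2]{Amb05}.
\item[(A2)] There are smooth projective varieties $\overline Z$ and $S$, a generically finite surjection $\tau:\overline Z\to Z$, a contraction $\rho:\overline Z\to S$, and a big $\QQ$-divisor $M_S$ on $S$, such that
\[
\tau_*\rho^*M_S\sim_\QQ(\deg\tau)\,M_Z .
\]
Moreover, over a dense open subset of $\overline Z$, the family $X\times_Z\overline Z$ is the pullback of a family over $S$.
\end{enumerate}
Statement (A2) is \cite[Theorem~3.3]{Amb05}, after a Stein factorization and a passage to models on which the moduli b-divisors descend.

\begin{lemma}\label{lem-moduli}
There are a dense open subset $U_0\subset Z$ and nonconstant regular functions $u_1,\dots,u_r$ on $U_0$, with $r\ge0$, such that:
\begin{enumerate}
\item for $z,z'\in U_0$, we have $(X_z,\xi_z)\simeq(X_{z'},\xi_{z'})$ if and only if $u_j(z)=u_j(z')$ for all $j$;
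\item for small rational $\delta>0$, the divisor $M_Z-\delta\sum_j(u_j)_\infty$ is $\QQ$-linearly equivalent to an effective divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $U_0$ so that over it $g$ is flat, its fibers have canonical singularities and trivial canonical sheaf, and $g_*\xi$ is free and commutes with base change. A basis of $g_*\xi$ gives a morphism from $U_0$ to the Hilbert scheme of some $\PP^N$. Two polarized fibers are isomorphic exactly when their Hilbert points are in the same $\mathrm{PGL}_{N+1}$-orbit.

Let $\mathcal H$ be the closure of the union of the orbits meeting the image of $U_0$; it is irreducible. By Rosenlicht's theorem \cite{Ro56}, finitely many invariant regular functions separate the orbits of some dense invariant open subset of $\mathcal H$. This subset meets the image of $U_0$. We shrink $U_0$, pull these functions back, and discard the constant ones. This gives (1).

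Over a dense open subset of a general fiber of $\rho$, the family $X\times_Z\overline Z$ is a product with some fiber $F$. This subset is connected, so the restrictions of $\xi$ to the copies of $F$ are algebraically equivalent. By Lemma~\ref{lem-pol} and (1), each $\tau^*u_j$ is constant on the general fibers of $\rho$. Hence $\tau^*u_j=\rho^*v_j$ for a rational function $v_j$ on $S$. Since $M_S$ is big, $M_S-\delta\sum_j(v_j)_\infty$ is $\QQ$-linearly equivalent to an effective divisor for small $\delta$. We apply $\tau_*\rho^*$, and note that
\[
\tau_*\rho^*(v_j)_\infty\ge\tau_*(\tau^*u_j)_\infty=(\deg\tau)\,(u_j)_\infty .
\]
This gives (2).
\end{proof}

The divisors $(u_j)_0$, $(u_j-1)_0$ and $(u_j)_\infty$ are linearly equivalent. By Lemma~\ref{lem-moduli}(2), there is thus an effective $\QQ$-divisor $B_1\sim_\QQ\Delta_Z+M_Z$ whose support contains $\Supp\Delta_Z$ and all these divisors. We set
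\[
B:=(1-\varepsilon)B_0+\varepsilon B_1
\]
for a small rational $\varepsilon>0$. Both $K_Z+B_0$ and $K_Z+B_1$ are $\QQ$-linearly trivial, so $(Z,B)$ is a klt Calabi--Yau pair.

Let $\Gamma_0\subset\PsAut(Z,B)$ be the subgroup preserving each component of $B$. It has finite index. By Lemma~\ref{lem-three}, it fixes every $u_j$.

\subsection{Twists of the generic fiber}

For $\gamma\in\Gamma_0$, let $(X_K^\gamma,\xi_K^\gamma)$ be the base change of $(X_K,\xi_K)$ by the automorphism $\gamma$ of $\Spec K$. Consider the $K$-scheme of finite type
\[
I_\gamma:=\mathrm{Isom}_K\bigl((X_K,\xi_K),(X_K^\gamma,\xi_K^\gamma)\bigr).
\]
By Lemma~\ref{lem-moduli}(1), the polarized fibers over $z$ and $\gamma(z)$ are isomorphic for general $z\in Z$. So $I_\gamma$ is nonempty. Its geometric points form a torsor under the finite group
\[
\Phi:=\Aut(X_{\overline K},\xi_{\overline K}).
\]
We now bound its ramification, independently of $\gamma$.

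\begin{lemma}\label{lem-sep}
Let $R$ be a discrete valuation ring, essentially of finite type over $\CC$. For $i=1,2$, let $\cX_i$ be a normal flat projective $R$-scheme with geometrically connected fibers, with $\omega_{\cX_i/R}$ trivial, and with special fiber $F_i$. Let $\xi_i$ be a relatively ample line bundle on $\cX_i$. Assume that $(\cX_1,F_1)$ is plt and $(\cX_2,F_2)$ is log canonical. Then every isomorphism between the polarized generic fibers extends to an isomorphism $(\cX_1,\xi_1)\simeq(\cX_2,\xi_2)$.
\end{lemma}

\begin{proof}
We identify the generic fibers. Let $t$ be a uniformizer of $R$. Generators of the sheaves $\omega_{\cX_i/R}$ differ by an element of the fraction field of $R$, so we can choose them with $\omega_2=t^m\omega_1$ for an integer $m$. If $A_i(v)$ denotes the log discrepancy of a divisorial valuation $v$ for $(\cX_i,F_i)$, then
\[
A_2(v)=A_1(v)+m\,v(t).
\]
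Both $A_1$ and $A_2$ are nonnegative. By the plt assumption, $F_1$ is a prime divisor, and it is the only zero of $A_1$. Taking for $v$ the valuation of $F_1$ gives $m\ge0$. Taking for $v$ the valuation of a component of $F_2$ then gives $m=0$ and $A_1(v)=0$. Hence $F_2$ is a prime divisor, and $\cX_1\dto\cX_2$ is an isomorphism in codimension one.

The line bundles $\xi_1$ and $\xi_2$ agree on the generic fiber. So they agree in codimension one up to a multiple of the special fiber, which is a principal divisor. Their section rings are therefore isomorphic, and taking $\mathrm{Proj}$ concludes the proof.
\end{proof}

For all but finitely many prime divisors $P\subset Z$, the fiber of $g$ over the generic point of $P$ is normal with canonical singularities. Let $\Sigma$ be the union of $\Supp B$ and of the remaining prime divisors. Let $U$ be the smooth locus of $Z\setminus\Sigma$.

\begin{lemma}\label{lem-unram}
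Let $\gamma\in\Gamma_0$, and let $L$ be the residue field of a point of $I_\gamma$. The normalization of $U$ in $L$ is \'etale over $U$.
\end{lemma}

\begin{proof}
By purity of the branch locus, it suffices to show that $L/K$ is unramified at each prime divisor $P\not\subset\Sigma$. Let $R=\OO_{Z,P}$. Let $\cX_1$ be the base change of $X$ to $R$. Let $\cX_2$ be the base change of $X$ along
\[
\Spec R\xrightarrow{\ \gamma\ }\Spec\OO_{Z,\gamma(P)}\to Z .
\]
Both are flat and Gorenstein over $R$, with trivial relative dualizing sheaf, and both are polarized by $\xi$.

The special fiber $F_1$ is canonical, so $(\cX_1,F_1)$ is plt by inversion of adjunction. Since $\gamma$ preserves $\Supp B$, the divisor $\gamma(P)$ is not a component of $B$, and so it is not a component of $\Delta_Z$. Hence $(\cX_2,F_2)$ is log canonical. These two properties are preserved by finite base change; see \cite[Theorem~5.50]{KM98} and \cite[Section~2.1]{Ko23}.

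Let $I$ be the scheme of polarized isomorphisms from $\cX_1$ to $\cX_2$ over $R$. Its generic fiber is $I_\gamma$. Its fibers are finite by Lemma~\ref{lem-pol}, and reduced because the characteristic is zero. So $I$ is unramified over $R$. Let $I'\subset I$ be the closure of the given point, with its reduced structure. It is flat and unramified over $R$, hence \'etale.

Let $R'$ be a valuation ring of $L$ lying over $R$. By Lemma~\ref{lem-sep} applied over $R'$, the map $\Spec L\to I'$ extends to $\Spec R'$. So $R'$ dominates a local ring of $I'$. That local ring is a discrete valuation ring with fraction field $L$, so it equals $R'$. Therefore $R'$ is unramified over $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro-birlift}]
The fields $L$ in Lemma~\ref{lem-unram} have degree at most $|\Phi|$ over $K$. The group $\pi_1(U)$ is finitely generated, so $U$ has finitely many connected \'etale covers of such degree. Hence there is one finite Galois extension $K'/K$ over which all the geometric points of all the $I_\gamma$ are defined.

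Each $(X_K^\gamma,\xi_K^\gamma)$ is thus a $K'/K$-form of $(X_K,\xi_K)$. Isomorphism classes of such forms inject into the finite set $H^1(\mathrm{Gal}(K'/K),\Phi)$. So the isomorphism class of $(X_K,\xi_K)$ has a finite $\Gamma_0$-orbit. Let $\Gamma$ be its stabilizer.

For $\gamma\in\Gamma$, compose a polarized isomorphism $X_K\to X_K^\gamma$ with the projection $X_K^\gamma\to X_K$. This defines $h\in\Bir(X)$ with $g\circ h=\gamma\circ g$. The class $h^*\xi-\xi$ is trivial on the generic fiber, so it is represented by a vertical divisor.
\end{proof}

\subsection{From birational maps to automorphisms}

\begin{proof}[Proof of Theorem~\ref{thm-lift}]
Take $B$ as in Proposition~\ref{pro-birlift}. Let $H\subset\Bir(X)=\PsAut(X)$ be the group of maps $h$ which cover an element $\gamma_h\in\Aut(Z,B)$, and for which $h^*\xi-\xi$ is linearly equivalent to a vertical divisor. By Proposition~\ref{pro-birlift}, the image of $H$ has finite index in $\Aut(Z,B)$. It remains to show that $H\cap\Aut(X)$ has finite index in $H$.

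Let $V\subset N^1(X/Z)_\RR$ be the span of the vertical divisors. A vertical divisor becomes effective after adding the pullback of a suitable Cartier divisor on $Z$. So the cone $\Pi:=\RR_{\ge0}\,\xi+V$ is spanned by finitely many effective divisors.

Each $h\in H$ is an SQM of $X$ over $Z$, if we map its target to $Z$ by $\gamma_h^{-1}\circ g$. Its relative ample cone contains $h^*\xi\in\Pi$. By (M3), finitely many SQMs arise in this way. If $h$ and $h'$ give the same SQM, then $h'\circ h^{-1}$ is an automorphism of $X$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-face}]
By Lemma~\ref{lem-rc}, the base $Z$ is rationally connected. Take $B$ as in Theorem~\ref{thm-lift}. The image of $\Aut(X;g)$ in $\Aut(Z)$ contains a finite index subgroup of $\Aut(Z,B)$. Both statements now follow from Lemma~\ref{lem-base}(1) and Proposition~\ref{pro-looij}.
\end{proof}

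\section{Fibrations of relative dimension at most two}\label{sec-small}

From now on, $X$ is an irreducible Calabi--Yau variety. This section is devoted to the following statement.

\begin{proposition}\label{pro-small}
The fibrations of $X$ of relative dimension at most two form finitely many $\Aut(X)$-orbits.
\end{proposition}

We first control the function field of the base, and then the models of the base and of the total space.

\begin{lemma}\label{lem-fields}
As $f:X\to Y$ ranges over the fibrations of relative dimension at most two, the subfields $f^*\CC(Y)\subset\CC(X)$ lie in finitely many $\Bir(X)$-orbits.
\end{lemma}

\begin{proof}
Since $X$ is terminal, the general fiber of $f$ is smooth. It is thus an elliptic curve, an abelian surface or a K3 surface. Take $\cX\to\cY\to T$ as in Theorem~\ref{thm-efgms}. Let $T_0\subset T$ be the set of closed points $t$ such that $\cX_t\to\cY_t$ is birationally equivalent to one of our fibrations of $X$. By Noetherian induction, we may assume that $T$ is integral and that $T_0$ is dense. It then suffices to show that the points of $T_0$ in some dense open subset of $T$ give a single orbit.

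After shrinking $T$ and taking a resolution, we may assume that $T$ is smooth, that $\cX\to T$ is smooth with connected fibers, and that $\cY\subset\PP^N\times T$. The fibers of $\cX\to T$ have geometric genus one. So there is a minimal model $\cX'$ of $\cX$ over $T$, by Theorem~\ref{thm-gmm}. Shrinking $T$ again, each $\cX'_t$ is terminal, has nef canonical class, and is birational to $\cX_t$. For $t\in T_0$, it is therefore isomorphic to $X$ in codimension one.

By Theorem~\ref{thm-ser}, there is a dominant morphism $T'\to T$ from a smooth variety such that $\cX\times_TT'$ is birational to $X\times T'$ over $T'$. Let $\widetilde X\to X$ be a resolution. The map $\cX\to\cY$ induces a rational map
\[
\psi:\widetilde X\times T'\dto\PP^N .
\]
It is given by sections of a line bundle $\mathcal G$ with no common divisorial zero. Since $H^1(\widetilde X,\OO_{\widetilde X})=0$, the restriction of $\mathcal G$ to $\widetilde X\times\{s\}$ is a line bundle $G$ which does not depend on $s\in T'$. For general $s$, the map $\psi_s$ is given by a linear subsystem of $|G|$ with no fixed component. Let $K_G\subset\CC(X)$ be the field generated by the ratios of all sections of $G$.

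Suppose that $s$ is general and lies over a point of $T_0$, with corresponding fibration $f:X\to Y$. Then $\psi_s$ equals $f\circ h$, up to a birational map of the target, for some $h\in\Bir(X)$. Hence $h^*f^*\CC(Y)\subset K_G$.

Conversely, let $D$ be a member of the subsystem defining $\psi_s$. As this system has no fixed component, no component of $D$ dominates $Y$ under $f\circ h$. Let $u$ be a rational function with poles bounded by $D$. Since $h$ is an isomorphism in codimension one, the function $u\circ h^{-1}$ on $X$ has only $f$-vertical poles. It is thus constant on the general fibers of $f$, and lies in $f^*\CC(Y)$. So $h^*f^*\CC(Y)=K_G$, which does not depend on $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro-small}]
Fix a fibration $f_0:X\to Y_0$ of relative dimension at most two, and let $K=f_0^*\CC(Y_0)$. Let $\mathcal M$ be the set of diagrams
\[
X\dto X'\xrightarrow{\ f'\ }Y',
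\]
where the first map is an SQM and $f'$ is a fibration defining the subfield $K$. By Lemma~\ref{lem-fields}, it suffices to show that the morphisms $f'$ form finitely many isomorphism classes. We view each $Y'$ as a model of $K$, and its prime divisors as valuations of $K$.

\smallskip\noindent\emph{Step 1. There is a member $f^\sharp:X^\sharp\to Y^\sharp$ of $\mathcal M$ such that every map $Y^\sharp\dto Y'$ is a birational contraction.}

A prime divisor $P$ of some $Y'$ is dominated by a prime divisor $E$ of $X$. The restriction of $\mathrm{ord}_E$ to $K$ is a positive multiple of $\mathrm{ord}_P$. If $P$ is not a divisor on $Y_0$, then $f_0(E)$ has codimension at least two. There are finitely many such $E$. So we can find members $f_j:X_j\to Y_j$ of $\mathcal M$, for $0\le j\le r$, such that every prime divisor of every $Y'$ is a divisor on some $Y_j$.

Let $H_j$ be a very ample divisor on $Y_j$. Let $D$ be the sum of the strict transforms on $X$ of the divisors $f_j^*H_j$. The system $|D|$ has no fixed component. By (M2), it becomes semiample on an SQM $X^\sharp$, and defines a contraction $f^\sharp:X^\sharp\to Y^\sharp$. The divisor $D$ is $f_0$-vertical and $|D-f_0^*H_0|$ is nonempty, so $f^\sharp$ defines the field $K$.

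Let $P\subset Y_j$ be a prime divisor, dominated by $E\subset X$. Multiply the sections of $H_j$ by fixed sections of the other $H_k$ whose pullbacks do not vanish along $E$. We get sections of $D$ whose ratios, restricted to $E$, generate $\CC(P)$. Hence $\dim f^\sharp(E)\ge\dim P$. As $E$ is vertical, $f^\sharp(E)$ is a divisor, and it is the center of $\mathrm{ord}_P$. This completes Step~1.

\smallskip\noindent\emph{Step 2. Finiteness.}

The variety $Y^\sharp$ is rationally connected by Lemma~\ref{lem-rc}. Proposition~\ref{pro-birlift}, applied to $f^\sharp$, gives a klt Calabi--Yau pair $(Y^\sharp,B)$ and a finite index subgroup $\Gamma\subset\PsAut(Y^\sharp,B)$ whose elements lift to $\Bir(X)$. These lifts preserve $K$. They act on $\mathcal M$ by composition with the SQM $X\dto X'$, and this does not change the morphism $f'$.

By Step~1 and Lemma~\ref{lem-base}(2), the maps $Y^\sharp\dto Y'$ lie in finitely many $\Gamma$-orbits. We may therefore assume that $Y'$ is one of finitely many models of $K$. For a fixed model $Y'$, the corresponding varieties $X'$ are SQMs of one another over $Y'$. By Theorem~\ref{thm-ms}, they form finitely many isomorphism classes over $Y'$.
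\end{proof}

\section{Application to the Cone Conjecture}\label{sec-appl}

\subsection{Finiteness of fibrations}

For a contraction $f:X\to Y$, we set $d(f)=\dim Y$. We write $f\le g$ if $f$ factors through $g$. If $f\le g$ and $f\ne g$, then the target of $g$ has a larger Picard number than that of $f$. So chains of contractions of $X$ have bounded length.

The \emph{join} $f\vee f'$ of two contractions is the contraction given by the Stein factorization of $(f,f'):X\to Y\times Y'$. It is their least upper bound. The number $d(f\vee f')$ is the transcendence degree of the compositum of $\CC(Y)$ and $\CC(Y')$ in $\CC(X)$. It follows that, for $f'\le f''$ and any $f$,
\begin{equation}\label{eq-join}
d(f\vee f'')-d(f\vee f')\le d(f'')-d(f').
\end{equation}

\begin{lemma}\label{lem-max}
There is an accessible contraction $a:X\to A$ through which every accessible contraction of $X$ factors.
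\end{lemma}

\begin{proof}
Let $f_0\le\dots\le f_r=f$ and $f'_0\le\dots\le f'_s=f'$ be chains showing that $f$ and $f'$ are accessible. By \eqref{eq-join}, the chain
\[
f_0\le\dots\le f_r\le f\vee f'_1\le\dots\le f\vee f'_s
\]
shows that $f\vee f'$ is accessible. So a maximal accessible contraction has the required property.
\end{proof}

\begin{proposition}\label{pro-factor}
Assume that $a$ has relative dimension at most five, and let $f$ be a fibration of $X$. Then $f$ factors through a fibration $g$ such that either $g=a$, or $g$ has relative dimension at most two.
\end{proposition}

\begin{proof}
Let $n=\dim X$, and let $a_0\le\dots\le a_r=a$ be a chain showing that $a$ is accessible.

Suppose first that $d(f\vee a)=n$. We have $f\vee a_0=f$ and $d(f)<n$. So there is a largest $k<r$ with $d(f\vee a_k)<n$. By \eqref{eq-join},
\[
n-d(f\vee a_k)=d(f\vee a_{k+1})-d(f\vee a_k)\le2,
\]
and we take $g=f\vee a_k$.

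Suppose next that $d(f\vee a)<n$, and take $g=f\vee a$. If $d(g)\le d(a)+2$, then $g$ is accessible, so $g=a$. Otherwise $d(g)\ge d(a)+3\ge n-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor-cone}]
Assume first the hypothesis of Theorem~\ref{main}(2). By Lemma~\ref{lem-max}, the contraction $a$ has relative dimension at most five. By Propositions~\ref{pro-small} and~\ref{pro-factor}, there are finitely many fibrations $g_k:X\to Z_k$ such that, up to $\Aut(X)$, every fibration of $X$ factors through some $g_k$. Applying Corollary~\ref{cor-face} to each $g_k$ proves (2), and hence also (1) in this case.

If that hypothesis fails, then $a$ has relative dimension at least six, so it is a fibration. Every accessible fibration factors through it. Corollary~\ref{cor-face}, applied to the single fibration $g_1:=a$, proves (1).

In both cases, let $\Pi$ be the sum of the fundamental domains that Corollary~\ref{cor-face} attaches to the $g_k$. By (M1), a non-big class $\alpha\in\Nefe(X)$ is the pullback of an ample class by a fibration $f$, and $d(f)$ is the numerical dimension of $\alpha$. If $f$ factors through $g_k$, then $\alpha\in g_k^*\Nefe(Z_k)\subset\Aut(X)\cdot\Pi$. Corollary~\ref{cor-cone} follows.
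\end{proof}

\begin{remark}
The numbers two and five enter only through Proposition~\ref{pro-small}. Suppose that the fibrations of $X$ of relative dimension at most $k$ form finitely many $\Aut(X)$-orbits. The same proof then gives Theorem~\ref{main} with steps of dimension at most $k$ in the towers, and with $2k+1$ in place of five. Thus finiteness for small fibers always implies finiteness for small bases.
\end{remark}

\subsection{Fiber products over curves}

We now take $X=W_1\times_CW_2$ as in Theorem~\ref{thm-fp}. The projections $p_i$ are flat fibrations, so the $W_i$ are smooth. They are rationally connected by Lemma~\ref{lem-rc}, and $C\simeq\PP^1$. We write $F$ for the class of a fiber over $C$, on either $W_i$.

Let $C_i\to W_i$ be nonconstant morphisms from smooth irreducible projective curves. Set $e_i=F\cdot C_i$, and assume that $e_2>0$. Then $C_1\times_CC_2$ is a curve mapping to $X$. For $D_i\in N^1(W_i)_\RR$, the projection formula gives
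\begin{equation}\label{eq-fp}
(p_1^*D_1+p_2^*D_2)\cdot(C_1\times_CC_2)=e_2\,(D_1\cdot C_1)+e_1\,(D_2\cdot C_2).
\end{equation}

\begin{lemma}\label{lem-psef}
We have $\Pseff(X)=p_1^*\Pseff(W_1)+p_2^*\Pseff(W_2)$.
\end{lemma}

\begin{proof}
One inclusion is clear. For the other, let $D=p_1^*D_1+p_2^*D_2$ be pseudoeffective. Call an irreducible curve \emph{covering} if it is a general member of a family of curves dominating the ambient variety. By \cite{BDPP}, a class is pseudoeffective if and only if it is nonnegative on all covering curves.

If a covering curve $C_1$ of $W_1$ lies in a fiber of $\phi_1$, then the curves $C_1\times\{w_2\}$ cover $X$. Hence $D_1\cdot C_1\ge0$. The same holds for $W_2$.

Now let $\cC_i\to T_i$ be dominant families of smooth irreducible curves mapping to $W_i$, with $e_1,e_2>0$. Let $\cC_i^\circ\subset\cC_i$ be the dense open subset where the evaluation map is flat. Then $\cC_1^\circ\times_C\cC_2^\circ$ is flat over $X$, so the preimage of any divisor $E\subset X$ is nowhere dense in it. This preimage thus meets a general fiber over $T_1\times T_2$ in a finite set. Every component of $C_1\times_CC_2$ dominates both $C_1$ and $C_2$. So for general members $C_i$, no component maps into $E$. It follows that \eqref{eq-fp} is nonnegative for effective classes, and hence for $D$:
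\[
\frac{D_1\cdot C_1}{F\cdot C_1}+\frac{D_2\cdot C_2}{F\cdot C_2}\ge0 .
\]
Let $t$ be the infimum of the first term over all covering curves $C_1$ with $F\cdot C_1>0$. By the inequality, $t$ is finite, and the classes $D_1-tF$ and $D_2+tF$ are nonnegative on all covering curves. They are therefore pseudoeffective, and their pullbacks add up to $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fp}]
We have $0=K_X=p_1^*K_{W_1}+p_2^*K_{W_2/C}$. Fix $C_2$ in \eqref{eq-fp} and let $C_1$ vary. This shows that $-K_{W_1}\equiv b_1F$ for a rational number $b_1$, which is positive because $W_1$ is uniruled. Likewise $-K_{W_2}\equiv b_2F$ with $b_2>0$.

Fix an integer $N>\max(2,b_1,b_2)$. Let $B_i$ be the sum of $N$ distinct smooth fibers of $\phi_i$, each with coefficient $b_i/N$. Then $(W_i,B_i)$ is a klt Calabi--Yau pair. Let $\Gamma_i\subset\PsAut(W_i,B_i)$ be the finite index subgroup preserving each of these fibers. By Lemma~\ref{lem-three}, it acts trivially on $C$. By Theorems~\ref{thm-xu} and~\ref{thm-glsw}, there is a rational polyhedral cone $\Pi_i$ with $\Gamma_i\cdot\Pi_i=\Eff(W_i)$.

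The group $\Gamma_1\times\Gamma_2$ acts on $X$ by pseudo-automorphisms. Since the $p_i$ are flat, this action is compatible with the maps $p_i^*$. Set $\Pi=p_1^*\Pi_1+p_2^*\Pi_2\subset\Eff(X)$. A big class on $X$ stays pseudoeffective after subtracting the pullbacks of small ample classes on $W_1$ and $W_2$. By Lemma~\ref{lem-psef}, it is thus a sum of pullbacks of big classes, and so it lies in $(\Gamma_1\times\Gamma_2)\cdot\Pi$.

The action of $\Bir(X)$ on the big cone is therefore of polyhedral type. By Proposition~\ref{pro-looij}, the set $\Bir(X)\cdot\Pi$ is the convex hull of the rational pseudoeffective classes. As $\Pi\subset\Eff(X)$, this set equals $\Eff(X)$, and the effective Cone Conjecture holds for $X$.

Theorem~\ref{thm-glsw} gives the movable Cone Conjecture, the finiteness of minimal models, and Conjecture~\ref{conj}(2) for each of them. Conjecture~\ref{conj}(1) follows from (2) by considering the faces of a fundamental domain, as in the proof of Lemma~\ref{lem-base}.
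\end{proof}

\end{document}
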